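# FINITE-TIME SINGULARITIES OF THE DONALDSON FLOW ON SYMPLECTIC FOUR-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson's flow of symplectic forms on a closed Riemannian 4-manifold is shown not to exist for all time. If the metric is real-analytic on some open set, every isotopy class of symplectic forms contains a form whose flow blows up in finite time, at the rate $(T-t)^{-1}$. On flat tori, hyperkähler K3 surfaces and the Fubini–Study $\mathbf{CP}^2$, this happens at energies arbitrarily close to the minimum. The proof reparametrizes the flow into a degenerate parabolic flow of maps, and regularizes it in the one direction where parabolicity is lost.

## 1. Introduction

A basic question about a closed symplectic 4-manifold is whether cohomologous symplectic forms on it are isotopic [Sa]. In 1999, Donaldson [D] proposed a parabolic approach for hyperkähler surfaces: deform a symplectic form within its cohomology class along the gradient of a moment map energy, and try to show that it reaches the minimum. The flow makes sense on any Riemannian 4-manifold, and its general theory was developed by Krom and Salamon [KS].

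More specifically, let $(M,g)$ be a closed, connected, oriented Riemannian 4-manifold, and let $\rho$ be a symplectic form inducing the orientation. Set

$$u=\frac{\rho\wedge\rho}{2\,dv_g},\qquad E(\rho)=\int_M\frac{|\rho^+|^2}{u}\,dv_g,\qquad \Theta=\frac{*\rho}{u}-\frac{|\rho|^2}{2u^2}\,\rho .$$

The first variation of $E$ is $\int\Theta\wedge\delta\rho$. Since $2u=|\rho^+|^2-|\rho^-|^2$, we have $E\ge 2\,\mathrm{Vol}(M)$, with equality exactly when $\rho$ is self-dual. The Donaldson flow is

$$\partial_t\rho=-d(\iota_Y\rho),\qquad\text{where}\quad \rho\wedge Y^\flat=-d\Theta. \tag{1.1}$$

In the notation of [KS], this is $\partial_t\rho=d*^\rho d\Theta^\rho$.

There has been some evidence in favor of this program. Krom [K] proved short-time existence, uniqueness, and stability near a minimum. On $\mathbf{CP}^2$, the Fubini–Study form is the only critical point in its class [KS]. The Kähler counterpart of (1.1), the $J$-flow, exists for all time by a theorem of Chen [C]. For related nonlinear Hodge flows, He [He] obtained long-time existence under a bound on $|\nabla\log u|$. To our knowledge, the long-time existence of (1.1) has remained open, and no finite-time singularity was known.

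The goal of this paper is to answer this question in the negative, including for all the manifolds just mentioned. There are three difficulties.

- At the singularities which we construct, $\rho$ becomes infinite, so they cannot be reached by perturbing a smooth solution of (1.1). We write $\rho=f_*\sigma$ for a fixed symplectic form $\sigma$, as in [D]. The singularity then becomes a critical point of the map $f$.
- The flow of $f$ is only weakly parabolic, because it is invariant under symplectomorphisms.
- Even modulo this invariance, the symbol degenerates in one further direction at a critical point of $f$. The first-order terms in this direction are not controlled by the diffusion.

Our approach is modeled on the short-time existence proof of Fei, Phong, Picard, and Zhang for the Type IIA flow [FPPZ, §4–5]. They find that a reparametrization and an integrability condition still leave a zero eigenvalue. They remove it by adding a term which vanishes on a special class of data, the primitive forms, and then show that this class is preserved.

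Here the special class consists of the maps which commute with a circle action. When $g$ has a circle symmetry, their strategy applies directly. In general the circle action exists only locally, does not preserve $g$, and the class is not preserved. We then produce the regularizing term from a time-dependent norm, by the classical device of a shrinking radius of analyticity [N, FT]. The new point is to take this radius proportional to the minimum of the Jacobian of $f$.

## 2. Main results

We use the following from [K]. Each smooth symplectic form is the initial value of a unique smooth solution of (1.1) on a maximal interval $[0,T)$. If $T<\infty$, then $\rho(t)$ does not converge in $C^2$ to a non-degenerate form as $t\to T$.

### 2.1 Formation of singularities

**Theorem 1.** *Assume that $g$ is real-analytic on some non-empty open set. Let $\rho_0$ be any symplectic form inducing the orientation, and let $\epsilon>0$. Then there is a symplectic form $\rho(0)$, obtained from $\rho_0$ by a diffeomorphism isotopic to the identity, with the following properties.*

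(a) *$E(\rho(0))\le E(\rho_0)+\epsilon$, and the maximal existence time of the flow satisfies $T<\epsilon$.*

(b) *For some $C>0$ and all $t<T$,*
$$\frac{1}{C(T-t)}\le\max_M|\rho(t)|\le\frac{C}{T-t},\qquad \frac{1}{C(T-t)}\le\max_M u(t)\le\frac{C}{T-t}.$$

(c) *$\rho(t)=(f_t)_*\rho_0$, where the diffeomorphisms $f_t$ converge in $C^7$ as $t\to T$ to a map with critical points.*

Einstein metrics are real-analytic [DK], and Kähler forms are self-dual. Thus we have:

**Corollary 1.** *On every flat $T^4$, every hyperkähler K3 surface, and the Fubini–Study $\mathbf{CP}^2$, there are symplectic forms isotopic to the Kähler form, with energy arbitrarily close to the absolute minimum, whose Donaldson flow blows up in finite time.*

### 2.2 The case of a circle symmetry

With symmetry, analyticity is not needed, and the flow of maps passes through the singularity.

**Theorem 2.** *Let $g$ be smooth, and assume that an effective circle action preserves $g$ and $\rho_0$. Then the conclusions of Theorem 1 hold with an invariant $\rho(0)$. Furthermore, $f_t$ extends smoothly past $T$ as a solution of the flow (3.3) below, and its Jacobian takes negative values immediately after $T$.*

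We do not treat smooth metrics which are nowhere analytic and have no symmetry. Our initial data are also special, so it remains possible that generic solutions exist for all time.

## 3. The Donaldson flow as a flow of maps

Fix a symplectic form $\sigma$ inducing the orientation. Let $dv_\sigma=\sigma^2/2$, and let $\{F,G\}=\pi^{ij}\partial_iF\,\partial_jG$ be its Poisson bracket. We always use Darboux coordinates on the source. For any smooth map $f:M\to M$, set

$$B^{ab}=\{f^a,f^b\},\qquad X^a=\{f^a,\cdot\,\},\qquad j=\frac{f^*dv_g}{dv_\sigma},\qquad \mathcal E(f)=\frac12\int|B|^2dv_\sigma , \tag{3.1}$$

where $|B|^2=\frac12B^{ab}B_{ab}$ and indices are lowered with $g(f)$. The vector fields $X^a$ are divergence-free.

Let $\tau(f)$ be the negative gradient of $\mathcal E$ for the inner product $\int g(v,v')\,dv_\sigma$. An integration by parts gives

$$\tau^a=g_{bc}(f)\,\{f^b,\{f^c,f^a\}\}+Q^a(f;B). \tag{3.2}$$

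Here $Q^a$ is quadratic in $B$, with coefficients which are polynomials in $g$, $g^{-1}$, $\partial g$ evaluated at $f$. Thus the flow

$$\partial_tf=\tau(f) \tag{3.3}$$

makes sense whether or not $f$ is a diffeomorphism.

**Lemma 1.** *Let $f$ be an orientation-preserving diffeomorphism and $\rho=f_*\sigma$. Then*
$$j=\frac1u\circ f,\qquad |B|=\frac{|\rho|}{u}\circ f,\qquad \mathcal E(f)=E(\rho)-\mathrm{Vol}(M),\qquad \tau(f)=Y\circ f.$$
*The solutions of (1.1) starting at $\rho$ are exactly the forms $(f_t)_*\sigma$, where $f_t$ is a solution of (3.3) by diffeomorphisms starting at $f$.*

*Proof.* The first identity follows from $f^*(u\,dv_g)=dv_\sigma$. In a suitable oriented orthonormal frame, $\rho=\alpha e^{12}+\beta e^{34}$. Then $u=\alpha\beta$ and $|B|^2=\alpha^{-2}+\beta^{-2}$, which gives the second identity. The third follows from $|\rho|^2=2|\rho^+|^2-2u$.

A variation $\delta f=Y'\circ f$ produces $\delta\rho=-d\iota_{Y'}\rho$. Hence

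$$\delta\mathcal E=\int d\Theta\wedge\iota_{Y'}\rho=-\int\rho\wedge Y^\flat\wedge\iota_{Y'}\rho=-\int g(Y,Y')\,u\,dv_g .$$

This says that $\tau(f)=Y\circ f$. Finally, if $\partial_tf=Y\circ f$, then (1.1) is equivalent to $\partial_t(f^*\rho)=0$. Q.E.D.

### 3.1 The principal symbol and the integrability condition

Up to terms of first order in $v$, the linearization of (3.2) is

$$v\mapsto X^b(g_{bc}X^cv^a)-X^a(g_{bc}X^bv^c). \tag{3.4}$$

For a covector $\xi$, set $p^a=\pi^{ij}\partial_if^a\,\xi_j$. The principal symbol is then

$$v\mapsto |p|^2v-g(p,v)\,p. \tag{3.5}$$

The zero eigenvalue in the direction of $p$ comes from the invariance of $\mathcal E$ under Hamiltonian diffeomorphisms. This invariance gives $\int\tau_a\{f^a,\psi\}\,dv_\sigma=0$ for all functions $\psi$, and hence the integrability condition

$$X^a\big(g_{ab}(f)\,\tau^b\big)=0. \tag{3.6}$$

The second degeneracy occurs at critical points of $f$, where $p$ vanishes for some $\xi\neq0$.

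## 4. A map on the boundary of the diffeomorphism group

Assume that $M$ contains a closed solid torus $\mathcal T=S^1\times\overline D$, where $D\subset\mathbf R^3$ is a ball centered at $0$. Assume also that in its coordinates $(\theta,z)=(\theta,\mu,x,y)$ we have

$$\sigma=d\mu\wedge d\theta+dx\wedge dy. \tag{4.1}$$

We use the same coordinates on the target, numbered $0,1,2,3$. Let $Z=\{z=0\}$ be the core circle.

**Lemma 2.** *For any $\epsilon>0$, there are a ball $D_0\Subset D$ centered at $0$ and a smooth family of maps $\bar f_\lambda$, $0\le\lambda\le1$, with the following properties. Each $\bar f_\lambda$ is the identity outside $S^1\times D_0$, and has the form $(\theta,\Phi_\lambda(z))$ on $\mathcal T$. Moreover:*

(a) *For $\lambda<1$, $\bar f_\lambda$ is a diffeomorphism isotopic to the identity, and $\mathcal E(\bar f_\lambda)\le\mathcal E(\mathrm{id})+\epsilon$.*

(b) *The Jacobian of $\bar f_1$ vanishes exactly on $Z$, where $d\bar f_1=\mathrm{diag}(1,0,1,1)$.*

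(c) *The derivative of $j$ at $\bar f_1$ in the direction $\tau(\bar f_1)$ is strictly negative on $Z$.*

*Proof.* Let $D_0$ have radius $\delta$. Choose a smooth non-increasing function $\beta\geq 0$ on $[0,\infty)$ with $\beta(0)=1$, $\beta<1$ on $(0,\infty)$, and $\beta=0$ on $[1,\infty)$. Set

$$P_\lambda(z)=(q_\lambda(z),x,y),\qquad q_\lambda=\mu\big(1-\lambda\beta(|z|^2/\delta^2)\big).$$

Then $\partial_\mu q_\lambda\ge1-\lambda\beta$. So $P_\lambda$ is a diffeomorphism for $\lambda<1$, and the only critical point of $P_1$ is $0$. The first derivatives of $P_\lambda$ are bounded independently of $\delta$.

Let $A$ be a constant to be chosen. Let $R$ and $S$ be the time-one maps of the vector fields $\mu x\,\partial_x$ and $Ax^2\partial_\mu$, cut off near $0$. Both fields vanish to second order at $0$. So for any $A$ we can choose the cutoffs so that $R$ and $S$ are supported in $D_0$ and as $C^1$-close to the identity as we wish. Set

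$$\Phi_\lambda=S\circ P_\lambda\circ R .$$

Then (b) holds. Also $|B|$ is bounded independently of $\delta$ and $A$, while $S^1\times D_0$ has volume $O(\delta^3)$. This gives (a) for $\delta$ small. We fix such a $\delta$.

It remains to choose $A$. Near $Z$, the map $f=\bar f_1$ is given by

$$f^0=\theta,\qquad f^1=q_1(\mu,s,y)+As^2,\qquad f^2=s:=e^\mu x,\qquad f^3=y .$$

By (b), the derivative in (c) is a positive multiple of $\partial_\mu\tau^1$. So it suffices to compute $\tau^1$ on the set $L=\{x=y=0\}$.

On $L$, both $f$ and $B$ are independent of $A$, and hence so is $Q^1$. In the first term of (3.2), the contribution of $c=1$ is zero. For $b=1$, the functions $f^1$ and $B^{c1}$ are independent of $\theta$, so

$$\{f^1,B^{c1}\}=\partial_xf^1\,\partial_yB^{c1}-\partial_yf^1\,\partial_xB^{c1}.$$

This vanishes on $L$, because $f^1$ is even in $x$ and in $y$. For $b,c\neq1$, the part of $\{f^b,\{f^c,f^1\}\}$ which depends on $A$ is

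$$2A\big(B^{b2}B^{c2}+s\{f^b,B^{c2}\}\big).$$

On $L$ we have $s=0$, $B^{02}=B^{22}=0$ and $B^{32}=-e^\mu$. Therefore

$$\tau^1=\tau^1|_{A=0}+2A\,g_{33}(f)\,e^{2\mu}\qquad\text{on }L.$$

Since $\partial_\mu f=0$ on $Z$, we obtain

$$\partial_\mu\tau^1=\partial_\mu\tau^1|_{A=0}+4A\,g_{33}\qquad\text{on }Z. \tag{4.2}$$

This is negative on all of $Z$ once $-A$ is large. Q.E.D.

From now on the family $\bar f_\lambda$ is fixed. We write $\eta=1-\lambda$, and $j_*(t)=\min_Mj(f_t)$.

**Lemma 3.** *There are constants $\delta_1,c,C>0$ with the following property. If $f_t$ solves (3.3) and stays within $\delta_1$ of $\bar f_1$ in $C^3$, then $C^{-1}\le|B|\le C$, and $j_*$ is Lipschitz with*
$$-C\le j_*'\le-c\qquad\text{almost everywhere}. \tag{4.3}$$
*Moreover $0<j_*(0)\le C\eta$ if $f_0=\bar f_\lambda$ with $\lambda<1$.*

*Proof.* The map $\bar f_1$ has rank at least 3 everywhere, so $B(\bar f_1)$ has no zeros. Along (3.3), $\partial_tj$ is a continuous function of the 3-jet of $f$. By Lemma 2(c), there is a neighborhood $\mathcal O$ of $Z$ on which $\partial_tj\le-c$ for $\delta_1$ small. Since $j(\bar f_1)$ vanishes on $Z$ and has a positive lower bound outside $\mathcal O$, the minimum of $j$ is attained in $\mathcal O$ for $\delta_1$ small. This gives (4.3). The last statement is clear. Q.E.D.

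Thus we only have to show that the solution starting from $\bar f_\lambda$ stays close to $\bar f_1$ for a time independent of $\eta$.

## 5. A parabolic regularization: proof of Theorem 2

Take $\sigma=\rho_0$, and let $K$ generate the circle action. By the equivariant Darboux theorem, a free orbit has a neighborhood with coordinates satisfying (4.1) and $K=\partial_\theta$. The maps $\bar f_\lambda$ are then equivariant.

For $f$ near $\bar f_1$, write $f=\exp_{\bar f_1}w$ and set

$$\psi=\pi^{ij}g(\partial_i\bar f_1,\nabla_jw).$$

Consider the flow

$$\partial_tf=\tau(f)+\{f,\psi\}+\nabla_K\big(df(K)-K\circ f\big). \tag{5.1}$$

The second term is a reparametrization in the manner of DeTurck [DeT]. The third is the regularization, and it vanishes on equivariant maps.

By (3.5), the symbol of (5.1) at $\bar f_1$ is $(|p|^2+\xi(K)^2)\,\mathrm{Id}$. Away from $Z$, we have $p\ne0$ for $\xi\neq 0$. On $Z$, Lemma 2(b) shows that $p=0$ only for multiples of $d\theta$, and $d\theta(K)=1$. Thus (5.1) is a quasilinear system for $w$ which is strongly parabolic near $w=0$.

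By the standard theory [T, Ch. 15], there is $t_0>0$ such that, for all small $\eta$, (5.1) has a unique smooth solution on $[0,t_0]$ starting at $\bar f_\lambda$. It depends continuously on $\lambda$ in $C^\infty$. The system is invariant under conjugation by the circle action. By uniqueness the solution is equivariant, so the third term drops out.

We remove the second term by composing with the Hamiltonian isotopy generated by $-\psi$. This gives a solution of (3.3), to which Lemma 3 applies after decreasing $t_0$ and $\eta$. So $j_*$ has a single zero $T\le C\eta/c<t_0$, and is negative afterwards.

For $t<T$, the map $f_t$ is a local diffeomorphism of degree one, hence a diffeomorphism. By Lemma 1, $(f_t)_*\sigma$ solves (1.1), with

$$\max u=1/j_*,\qquad |\rho|\circ f=|B|/j. \tag{5.2}$$

By (4.3), $c(T-t)\le j_*\le C(T-t)$. Together with Lemma 2(a), this proves Theorem 2. Q.E.D.

## 6. Estimates without symmetry: proof of Theorem 1

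### 6.1 Preliminary reductions

Choose a chart in which $g$ is analytic and $\rho_0$ is the standard form at the origin. Darboux's theorem gives a local diffeomorphism, tangent to the identity at the origin, which makes $\rho_0$ standard near the origin. After a cutoff, it becomes a diffeomorphism of $M$ arbitrarily $C^1$-close to the identity.

We may therefore replace $\rho_0$ by an isotopic form $\sigma$ which is standard near the origin, with an arbitrarily small change in $E$. Polar coordinates in the first symplectic plane then give a solid torus $\mathcal T$ satisfying (4.1), near which $g_{ab}(\theta,z)$ is real-analytic.

Let $\rho(t)$, $0\le t<T$, be the maximal solution starting at $(\bar f_\lambda)_*\sigma$. Let $f_t$ be the corresponding solution of (3.3), so that $j_*(t)>0$.

**Proposition 1.** *There are $t_0,\eta_0,C>0$ such that, for $\eta\le\eta_0$ and $t<\min(T,t_0)$, the maps $f_t$ are bounded by $C$ in $H^{12}$ and lie within $\delta_1$ of $\bar f_1$ in $C^3$.*

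The proof occupies §6.2–6.4.

### 6.2 Weighted norms

Choose concentric balls $D_0\Subset D_1\Subset D_2\Subset D$. Choose $\chi(z)\in C_c^\infty(D_1)$ with $0\le\chi\le1$ and $\chi=1$ on $D_0$. Choose $\zeta_0(z)\in C_c^\infty(D_2)$ with $\zeta_0=1$ on $D_1$. Set $\mathcal U_0=S^1\times D_2$.

Choose balls $\mathcal U_1,\dots,\mathcal U_n$, each relatively compact in a Darboux chart, whose closures miss $S^1\times\overline D_0$. Choose $\zeta_i\in C_c^\infty(\mathcal U_i)$ so that the interiors of the sets $\{\zeta_i=1\}$, $0\le i\le n$, cover $M$.

Each $\bar f_\lambda$ preserves each $\mathcal U_i$. So for $f$ close to $\bar f_\lambda$ we can use the same coordinates on source and target. In each chart, we set $h=f-\bar f_\lambda$.

For $r\ge0$ and $N\ge1$, let

$$|k|_N=\min(|k|,N),\qquad w(k,z)=e^{r\chi(z)|k|_N}.$$

On $\mathcal U_0$, let $W$ and $|D|_N$ multiply the $k$-th Fourier coefficient in $\theta$ by $w(k,z)$ and $|k|_N$ respectively. On the other charts, set $W=\mathrm{Id}$ and $\chi=0$. The cutoff $N$ makes $W$ bounded, so that all our norms are finite on smooth functions.

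We denote the $L^2$ norm of a chart by $\|\cdot\|$, and set

$$\|a\|_s=\sum_{|\alpha|\le s}\|W\partial^\alpha a\|,\qquad [a]=\sup_z\sum_kw(k,z)\,|\hat a_k(z)| .$$

On the other charts, $[a]$ is the sup norm.

**Lemma 4.** *There are $r_0,\delta_0>0$ such that the following hold for $r\le r_0$, with constants independent of $r$, $N$, and $\lambda$.*

(a) *$[ab]\le[a][b]$ and $[a]\le C\|a\|_3$.*

(b) *For each fixed $z$, in the norm of $L^2(S^1)$,*
$$\|W(ab)\|\le[a]\,\|Wb\|,\qquad\|W(ab)-aWb\|\le r\,[\partial_\theta a]\,\|Wb\|.$$

(c) *$\partial_jWa-W\partial_ja=r\,(\partial_j\chi)\,|D|_NWa$.*

(d) *Let $F$ belong to a fixed finite set of functions which are analytic near $\mathcal T$. If $[h]\le\delta_0$, then $[F(f)]\le C$.*

*Proof.* Omitting $z$, we have

$$w(k)\le w(k-l)\,w(l),\qquad |w(k)-w(l)|\le r\,|k-l|\,w(k-l)\,w(l).$$

With Young's inequality, this gives (b) and the first part of (a).

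For the second part of (a), apply the embedding $H^2(D_2)\subset L^\infty$ to $w\hat a_k$, use $|\partial_z^\gamma w|\le C(1+|k|)^{|\gamma|}w$, and sum over $k$ with the Cauchy–Schwarz inequality. Part (c) is a direct computation.

For (d), expand $F(\bar f_\lambda+h)$ in powers of $h$. By the Cauchy estimates, there is $r_1>0$ such that the $k$-th Fourier coefficient of $(\partial^\gamma F)(\theta,\Phi_\lambda(z))/\gamma!$ is at most $Cr_1^{-|\gamma|}e^{-r_1|k|}$. By (a), the series converges in the norm $[\,\cdot\,]$ if $r_0,\delta_0\le r_1/2$. Q.E.D.

On the other charts, (d) holds trivially for smooth $F$. We take $\delta_0$ so small that $[h]\le\delta_0$ keeps each $f(\overline{\mathcal U}_i)$ inside its chart.

### 6.3 The evolution of the derivatives of $f$

Let $m=12$. Set $v_0=h$, and $v_\alpha=\partial^\alpha f$ for $1\le|\alpha|\le m$. We consider monomials

$$F(f)\,\partial^{\beta_1}f\cdots\partial^{\beta_l}f,\qquad|\beta_i|\ge1,$$

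where $F$ is built from $g$, $g^{-1}$ and their derivatives. We use the following notation.

- A *coefficient* is a finite sum of monomials with all $|\beta_i|\le3$.
- $\mathcal A$ denotes a finite sum of terms $a\,\partial_jv_\beta$, where $|\beta|=m$ and $a$ is a coefficient.
- $\mathcal R$ denotes a finite sum of monomials with all $|\beta_i|\le m$, and at most one $|\beta_i|>8$.

The next lemma shows that the integrability condition gains one derivative on the second term of (3.4).

**Lemma 5.** *For $|\alpha|<m$ we have $\partial_tv_\alpha=\mathcal A+\mathcal R$. For $|\alpha|=m$, there are coefficients $b_{\alpha\beta}$ such that the function*
$$G_\alpha=g_{ab}X^av^b_\alpha+\sum_{|\beta|=m}b_{\alpha\beta}\cdot v_\beta$$
*satisfies*
$$\partial_tv^a_\alpha=X^b(g_{bc}X^cv^a_\alpha)-X^aG_\alpha+\mathcal A+\mathcal R,\qquad\partial_tG_\alpha=\mathcal A+\mathcal R. \tag{6.1}$$

*Proof.* Call $\sum(|\beta_i|-1)$ the excess of a monomial. The terms of $\tau$ have excess at most 1, and each spatial derivative raises the excess by at most 1. A monomial of excess at most $m+2$, with all $|\beta_i|\le m+1$, is of type $\mathcal A$ or $\mathcal R$. This proves the first statement.

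Next, apply $\partial^\alpha$ with $|\alpha|=m$ to (3.6), written as $X^a(g_{ab}\,\partial_tf^b)=0$. Keep the terms containing $m$ or $m+1$ spatial derivatives of $\partial_tf$. In all other terms, substitute $\tau$ for $\partial_tf$. The result is

$$g_{ab}X^a\partial_tv^b_\alpha+\sum_{|\beta|=m}b_{\alpha\beta}\cdot\partial_tv_\beta=\mathcal A+\mathcal R,$$

where the $b_{\alpha\beta}$ involve at most two derivatives of $f$. The left side differs from $\partial_tG_\alpha$ by terms in which $\partial_t$ falls on $g_{ab}X^a$ or on $b_{\alpha\beta}$. These are of type $\mathcal A+\mathcal R$, which proves the second equation in (6.1).

Finally, the terms of order $m+2$ in $\partial^\alpha\tau$ are given by (3.4) with $v=v_\alpha$. Since $X^a(b_{\alpha\beta}\cdot v_\beta)=\mathcal A+\mathcal R$, the first equation follows. Q.E.D.

### 6.4 The energy estimate

Fix $t_2<T$, and choose $N$ so that $Nj_*^2\ge1$ on $[0,t_2]$. No constant below will depend on $t_2$ or $N$. We take

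$$r(t)=\Lambda\, j_*(t),$$

where $\Lambda\ge1$ will be chosen later. Constants which depend on $\Lambda$ are written $C_\Lambda$.

Let $U$ range over the functions $Wv_\alpha$ with $|\alpha|\le m$ and $WG_\alpha$ with $|\alpha|=m$. Define

$$\mathcal N=\sum_{i,U}\|\zeta_iU\|^2,\qquad\mathcal D=\sum_i\sum_{|\alpha|=m}\|\zeta_i\,XWv_\alpha\|^2,\qquad\mathcal K=\sum_U\big\|\chi^{1/2}|D|_N^{1/2}U\big\|^2,$$

where $X=(X^0,\dots,X^3)$. On $\mathcal U_0$, the derivatives of $\bar f_\lambda$ are independent of $\theta$. So Lemma 4(d) gives $\mathcal N(0)\le\mathcal N_0$, with $\mathcal N_0$ independent of $\lambda$, $N$, and $r(0)\le r_0$.

We argue by continuity. Assume that on an interval $[0,t_1]\subset[0,t_2]$,

$$\mathcal N\le\mathcal N_0+1,\qquad r\le r_0,\qquad[h]\le\delta_0\ \text{ in each chart}. \tag{6.2}$$

We also assume that $\varepsilon:=\Lambda(t_1+\eta)$ is less than a small constant $\varepsilon_0$, which is independent of $\Lambda$.

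**Consequences of (6.2).** Since $w\ge1$ and the sets $\{\zeta_i=1\}$ cover $M$, the map $f$ is bounded in $H^m$. The weight is non-trivial only where $\zeta_0=1$, so $\|h\|_m\le C$ in each chart. By Lemma 4, every coefficient $a$ satisfies

$$[a]+[\partial_\theta a]+\|a\|_{C^2}\le C,$$

and we also have $\|W\mathcal R\|\le C$ and $\|\tau(f)\|_{m-2}\le C$.

Integrating $\partial_th=\tau$ without weights shows that $f_t$ is within $C(t+\eta)$ of $\bar f_1$ in $C^3$. So Lemma 3 applies if $\varepsilon_0$ is small, and

$$r'\le-c\Lambda,\qquad r\le C\Lambda\eta . \tag{6.3}$$

In particular, the weights decrease in time. We can then integrate $\partial_th=\tau$ with weights, and find $\|h\|_{m-2}\le Ct$. Since $\partial_\theta\partial\bar f_\lambda=0$, this gives

$$[h]\le Ct,\qquad[\partial_\theta\partial f]\le Ct\ \ \text{on }\mathcal U_0. \tag{6.4}$$

**Comparing $\partial$ with $X$.** By Cramer's rule, $j\,|\partial V|\le C|XV|$ for any function $V$. Since $r\le\Lambda j$, and $j\ge c$ on the support of $\partial\chi$, we obtain from (6.3) and (6.4)

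$$r|\partial V|\le C\Lambda|XV|,\qquad r\big([\partial_\theta\partial f]+|\partial\chi|\big)|\partial V|\le C\varepsilon|XV|. \tag{6.5}$$

This is the reason for our choice of $r$.

On $Z$, the map $\bar f_1$ has $X^0=-\partial_\mu$, $X^2=\partial_y$, and $X^3=-\partial_x$. So $X^0,X^2,X^3,\partial_\theta$ form a uniform frame near $Z$, while the $X^b$ form a uniform frame away from $Z$. Therefore

$$\partial_j=c_{jb}X^b+\kappa_j\partial_\theta, \tag{6.6}$$

where $c_{jb}$ and $\kappa_j$ are bounded in $C^2$, and $\kappa_j$ is supported in $S^1\times D_0$.

We now estimate the terms of $\mathcal N'$ in a given chart, and write $\zeta=\zeta_i$. Recall that all commutators with $W$ are supported where $\zeta=1$. Let $v=v_\alpha$ with $|\alpha|=m$, and let $V=Wv$.

**The second-order terms.** By Lemma 4(b),(c) and (6.5),

$$\|\zeta(W\partial v-\partial V)\|+\|\zeta(WXv-XV)\|\le C\varepsilon\|\zeta XV\|. \tag{6.7}$$

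Write $X^b\phi=\partial_j(e^{bj}\phi)$, where $e^{bj}=\pi^{ij}\partial_if^b$ is divergence-free. For any $\phi$, Lemma 4(c) and an integration by parts give

$$\langle WX^b\phi,\zeta^2V\rangle=-\big\langle W(e^{bj}\phi),\ \partial_j(\zeta^2V)+r(\partial_j\chi)|D|_NV\big\rangle .$$

By Lemma 4(b) and (6.5), it follows that

$$\big|\langle WX^b\phi,\zeta^2V\rangle+\langle\zeta W\phi,\zeta X^bV\rangle\big|\le C\|\zeta W\phi\|\big(1+\varepsilon\|\zeta XV\|\big). \tag{6.8}$$

First take $\phi=g_{bc}X^cv$. By Lemma 4(b), (6.3), and (6.7), the function $\zeta W\phi$ differs from $\zeta g_{bc}X^cV$ by at most $C\varepsilon\|\zeta XV\|$ in $L^2$. Then take $\phi=G_\alpha$, for which $\|\zeta W\phi\|\le C$.

For $\varepsilon_0$ small, we conclude that the first two terms of (6.1) contribute at most $-2c_1\mathcal D+C$ to $\mathcal N'$, for some $c_1>0$.

**The first-order terms.** The terms $\mathcal R$ contribute at most $C$. A term $\mathcal A$ contributes expressions $\langle W(a\,\partial_jv),\zeta^2U\rangle$, with $v$ and $V$ as above. By Lemma 4(b), (6.5), and (6.7),

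$$\|\zeta(W(a\,\partial_jv)-a\,\partial_jV)\|\le C\Lambda\|\zeta XV\|.$$

Using (6.6), we get

$$|\langle W(a\,\partial_jv),\zeta^2U\rangle|\le C\Lambda\,\mathcal D^{1/2}+|\langle a\kappa_j\partial_\theta V,U\rangle|. \tag{6.9}$$

The last pairing takes place on $S^1\times D_0$, where $\chi=\zeta=1$. The norms in the next three displays are taken over this set.

Let $\langle D\rangle$ be the multiplier $\langle k\rangle=1+|k|_N$. Since $\langle k\rangle\le\langle l\rangle\langle k-l\rangle$, multiplication by a $C^2$ function is bounded for the norm $\|\langle D\rangle^{1/2}\cdot\|$, uniformly in $N$. Hence

$$|\langle a\kappa_j\partial_\theta V,U\rangle|\le C\,\|\langle D\rangle^{-1/2}\partial_\theta V\|\,\|\langle D\rangle^{1/2}U\|.$$

Now $k^2/\langle k\rangle\le\langle k\rangle+k^2/N$. By our choice of $N$, we also have $N^{-1}|\partial_\theta V|^2\le C|XV|^2$. So

$$\|\langle D\rangle^{-1/2}\partial_\theta V\|^2\le C(1+\mathcal K+\mathcal D),$$

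while

$$\|\langle D\rangle^{1/2}U\|^2\le C(1+\mathcal K).$$

Altogether, the terms $\mathcal A$ contribute at most $c_1\mathcal D+C_1\mathcal K+C_\Lambda$, where $C_1$ is independent of $\Lambda$.

**The regularizing term.** We have $\partial_tW=r'\chi|D|_NW$. By (6.3), this contributes at most $-2c\Lambda\mathcal K$. It plays the role of the last term in (5.1), and like that term, it vanishes on functions independent of $\theta$.

**Conclusion.** Adding up the contributions, we obtain for almost every $t$

$$\mathcal N'\le-c_1\mathcal D+(C_1-2c\Lambda)\,\mathcal K+C_\Lambda . \tag{6.10}$$

Fix $\Lambda\ge\max(1,C_1/2c)$. Then $\mathcal N(t)\le\mathcal N_0+C_\Lambda t$.

Now choose $t_0$ and $\eta_0$ so small that $\Lambda(t_0+\eta_0)<\varepsilon_0$, and that this bound on $\mathcal N$, together with (6.3) and (6.4), makes the inequalities (6.2) strict whenever $t_1\le t_0$ and $\eta\le\eta_0$. For $\eta_0$ small, they are also strict at $t=0$. By continuity, (6.2) holds on $[0,\min(t_0,t_2)]$. Since $t_2<T$ was arbitrary, Proposition 1 follows. Q.E.D.

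### 6.5 End of the proof of Theorem 1

By Proposition 1 and Lemma 3,

$$0<j_*(t)\le C\eta-ct\qquad\text{for }t<\min(T,t_0).$$

Choose $\eta$ so that $C\eta/c<\min(t_0,\epsilon)$. Then $T\le C\eta/c<\epsilon$. With Lemmas 1 and 2(a), this proves (a).

Next, $\partial_tf=\tau(f)$ is bounded in $H^{10}\subset C^7$, so $f_t$ converges in $C^7$ to a map $f_T$. Suppose that $f_T$ had positive Jacobian. It would then be a diffeomorphism, and $\rho(t)$ would converge in $C^6$ to a non-degenerate form, contradicting the maximality of $T$. Thus $j_*(t)\to0$. This proves (c), after composing $f_t$ with the diffeomorphism of §6.1.

Finally, (4.3) gives $c(T-t)\le j_*(t)\le C(T-t)$. Part (b) now follows from (5.2) and the bounds on $|B|$. Q.E.D.

## 7. An example: the flat torus

On the flat torus, the mechanism can be seen without any estimates. Take $M=\mathbf R^4/\mathbf Z^4$, with Euclidean coordinates $(\theta,\mu,x,y)$ and $\sigma$ as in (4.1). Consider maps of the form

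$$f=(\theta,\phi^1(\mu,x),\phi^2(\mu,x),y).$$

On functions of $(\mu,x)$, we have $X^0=-\partial_\mu$, $X^3=-\partial_x$, and $X^1=X^2=0$. So (3.3) reduces to the linear heat equation $\partial_t\phi=\Delta\phi$ for a map $\phi:T^2\to T^2$, and $j=\det D\phi$.

The construction of Lemma 2, with the variable $y$ omitted, gives a limit of diffeomorphisms of $T^2$ whose only critical point is $0$. For a suitable $\beta$, it is given near $0$ by

$$\phi=\big(\delta^{-2}\mu(\mu^2+s^2)+As^2,\ s\big),\qquad s=e^\mu x.$$

At the origin we find

$$\partial_tj=\partial_\mu\Delta\phi^1=8\delta^{-2}+4A,$$

in agreement with (4.2). So for $A<-2\delta^{-2}$, the heat flow of the nearby diffeomorphisms acquires a critical point, and $\rho$ blows up.

The heat flow itself exists for all time and converges smoothly to a translation. Thus, after the singularity, $f_t$ eventually becomes a diffeomorphism again, and $(f_t)_*\sigma$ converges to $\sigma$. This suggests that Donaldson's program may still be viable for the flow of maps (3.3), provided critical points are allowed at intermediate times.
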